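# The remaining best constants in Burkholder's square function inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best constants, for general martingales, in $\|f\|_p\le C\|S(f)\|_p$ for $1<p<2$ and in $\|S(f)\|_p\le C\|f\|_p$ for $p>2$. The second is also the best constant in the Burkholder–Davis–Gundy inequality $\|S(f)\|_p\le C\|f^*\|_p$. Both are given by the zero of the solution of one scalar initial value problem with delay. For $p=4$ the constant is $\sqrt{1+\sqrt2}$. The equation and the extremal processes come from the single jump martingales of Herdegen and Herrmann.

## 1. Introduction

Let $f=(f_n)_{n\ge0}$ be a martingale with values in a real separable Hilbert space, with differences $d_0=f_0$ and $d_n=f_n-f_{n-1}$. Put
$$S(f)=\Big(\sum_n|d_n|^2\Big)^{1/2},\qquad f^*=\sup_n|f_n|,\qquad \|f\|_p=\sup_n\|f_n\|_p .$$
Burkholder [2] proved in 1966 that $\|f\|_p$ and $\|S(f)\|_p$ are comparable for $1<p<\infty$.

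### Previous results

With $p^*=\max(p,p/(p-1))$, Burkholder [3] proved
$$(p^*-1)^{-1}\|S(f)\|_p\le\|f\|_p\le(p^*-1)\|S(f)\|_p .$$
The left inequality is sharp for $p\le2$ and the right one for $p\ge2$ (for $p\ge3$ see also Pittenger [11]). To my knowledge, the other two cases have remained open for every $p\ne2$. See [9, Chapter 8] and [10, §6.2] for background. The following was known.

* For $p>2$, Garsia [6] proved $\|S(f)\|_p\le\sqrt{2p}\,\|f\|_p$; see also [1]. The order $\sqrt p$ is correct.
* At $p=1$, the sharp inequalities $\|f\|_1\le2\|S(f)\|_1$ and $\|S(f)\|_1\le\sqrt3\|f^*\|_1$ are due to Osękowski [8] and Burkholder [4], respectively.
* The two cases were solved for continuous martingales by Davis [5] and for conditionally symmetric martingales by Wang [12]. There the extremal ratio $\|f\|_p/\|S(f)\|_p$ is the first positive zero $\nu_p$ of the solution of
$$m''-xm'+pm=0,\qquad m(0)=1,\quad m'(0)=0.\tag{1}$$

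### New results

Fix $p>1$, $p\ne2$, and let $\sigma=\operatorname{sgn}(p-2)$. If $p>2$, let $J=[0,1)$ and let "ext" mean maximum. If $p<2$, let $J=[0,\infty)$ and let "ext" mean minimum. For $x,D>0$ write
$$\lambda=\sqrt{1+D^2},\qquad s=s(x,D)=\frac{D-x}{\lambda},\qquad I(x)=\{D:0\le s(x,D)\le x\}.$$
The function $s$ is strictly increasing in $D$, with limit $1$. Thus $I(x)=[x,2x/(1-x^2)]$ for $x<1$, and $I(x)=[x,\infty)$ for $x\ge1$. Consider
$$-w'(x)=\operatorname*{ext}_{D\in I(x)}\frac{\lambda^pw(s)-w(x)}{D},\qquad w(0)=1,\quad w'(x)=O(x)\ \text{ as }x\downarrow0.\tag{E}$$
The right side involves $w$ only on $[0,x]$.

**Theorem 1.** Problem (E) has a unique solution $w\in C^1(J)$. It is strictly decreasing and has a zero $c_p$. Every Hilbert-space-valued martingale satisfies
$$\|f\|_p\le c_p\|S(f)\|_p\qquad(1<p<2),\tag{2}$$
$$\|S(f)\|_p\le c_p^{-1}\|f\|_p\qquad(p>2).\tag{3}$$
Both constants are best possible, already for real martingales. The constant in (3) remains best possible if $\|f\|_p$ is replaced by $\|f^*\|_p$.

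Like $\nu_p$, the number $c_p$ is the zero of a special function, and I do not claim a closed form for general $p$. The iteration in Section 2 converges geometrically to that function. We also obtain explicit information.

**Theorem 2.**

(a) $c_4^{-1}=\sqrt{1+\sqrt2}$.

(b) For $p>2$, $\ \sqrt{p/2}\le c_p^{-1}\le\sqrt{p-1}$. For $1<p<2$, $\ \sqrt{2/p}\le c_p\le(3-p)^{1/p}$.

(c) $c_p<\nu_p$ for $p>2$, and $c_p>\nu_p$ for $p<2$. So jumps strictly increase both constants.

(d) As $p\to\infty$, $\sqrt p\,c_p$ converges to the zero of the solution of
$$-v'(x)=\max_{x\le D\le2x}\frac{e^{D^2/2}v(D-x)-v(x)}D,\qquad v(0)=1,\quad v'(x)=O(x).\tag{4}$$

### The idea

Herdegen and Herrmann [7] build martingales by prescribing a deterministic path $\varphi$ and the law of a random time at which the process jumps and then stays constant. The jump is then forced: if the hazard rate is $1/D(x)$, the process must jump to $\varphi-D\varphi'$.

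Take $\varphi(x)=x$, so that the martingale $N$ jumps by $-D$, and put $W(x,t)=t^{p/2}w(|x|/\sqrt t)$. The process $W(N,1+\sum(\Delta N)^2)$ follows the path $w$ and jumps to $\lambda^pw(s)$. It is therefore again a single jump martingale when $\lambda^pw(s)=w-Dw'$. Optimising over the hazard rate gives (E).

Concatenating these martingales will prove sharpness. For the inequalities we use Burkholder's special function method [3, 9], modifying $w$ beyond its zero as in [5, 12]. The main step, Proposition 5, shows that the restricted jumps in (E) control all jumps.

## 2. The initial value problem

Write $Q_u(x,D)=(\lambda^pu(s)-u(x))/D$. Call $D$ *optimal at $x$* if it attains the extremum in (E).

**Lemma 3.** Problem (E) has a unique solution $w\in C^1(J)$. For $x>0$,
$$w'(x)<0,\qquad \sigma\big(w'(x)+px\big)\le0.\tag{5}$$
For each $b\in J$, the optimal $D$ for $x\in(0,b]$ are uniformly bounded. As $x\downarrow0$, uniformly over optimal $D$,
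$$w'(x)=-px-\tfrac12p(p-2)x^3+O(x^5),\qquad D=2x+O(x^2),\qquad s=x+O(x^2).\tag{6}$$

*Proof.* **Step 1: a truncated problem.** Fix $0<b\in J$ and $b\le R<\infty$. Let $(E_R)$ be (E) on $[0,b]$ with the extra constraint $D\le R$. Put $K=4\sup_{0<D\le R}(\lambda^p-1)/D$. The set of $u\in C^1[0,b]$ with $u(0)=1$ and $u'(x)=O(x)$ is complete for the distance
$$\|u-\tilde u\|_b=\sup_{0<x\le b}e^{-Kx}\,|u'(x)-\tilde u'(x)|/x .$$
Since $s\le x\le D$,
$$|Q_u-Q_{\tilde u}|\le\frac1D\int_s^x|u'-\tilde u'|+\frac{\lambda^p-1}{D}\int_0^s|u'-\tilde u'|\le\frac34\,xe^{Kx}\|u-\tilde u\|_b .\tag{7}$$
The truncated extremum is continuous in $x$, and it is $O(x)$ for $u\equiv1$. Hence $\Phi u(x)=1-\int_0^x\operatorname{ext}Q_u$ is a contraction of this space, and $(E_R)$ has a unique solution. If $p>2$, the truncation is void for $R=2b/(1-b^2)$.

**Step 2: behaviour at zero.** Near $0$ the truncation is void for every $p$, and $D\le3x$. Let $w_0(x)=1-\frac p2x^2-\frac{p(p-2)}8x^4$. Taylor expansion gives, uniformly on $I(x)$,
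$$\lambda^pw_0(s)-w_0(x)+Dw_0'(x)=-\tfrac14p(p-2)\,D^2(D-2x)^2+O(x^6).\tag{8}$$
As $2x\in I(x)$, it follows that $\operatorname{ext}Q_{w_0}=-w_0'+O(x^5)$. Applying (7) on $[0,\delta]$ with $K$ fixed gives
$$\|w-w_0\|_\delta\le4\|\Phi w_0-w_0\|_\delta=O(\delta^4).$$
So $w'=w_0'+O(x^5)$, and (8) also holds for $w$. At an optimal $D$ its left side vanishes. This gives (6).

**Step 3: a priori bounds.** Let $w$ solve $(E_R)$ or (E), and put $u=1-w$. The choice $D=x$ and Bernoulli's inequality give $\sigma u'\ge\sigma(u/x+px/2)$. Thus $\sigma(u/x)'\ge\sigma p/2$. Integrating gives $\sigma u\ge\sigma px^2/2$, and then $\sigma u'\ge\sigma px$. This is the second part of (5), and it completes the proof for $p>2$.

Let $p<2$ and $b\ge1$. Since $s<1$, we now know that $w(s)\ge1-p/2>0$. By (6), $w'<0$ near $0$. At a first positive zero $x$ of $w'$ we would have $\lambda^pw(s)>w(s)\ge w(x)$ for every $D\in I(x)$, contradicting the equation. So $w'<0$ and $w\le1$. Consequently
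$$Q_w(x,D)\ge(1-p/2)D^{p-1}-1/D>pb\ge-w'(x)$$
for all $D\in I(x)$ beyond a threshold depending only on $p$ and $b$. For large $R$, therefore, $(E_R)$ and (E) have the same solutions on $[0,b]$. ∎

## 3. The optimal jumps

Let $c=c_p$ be the zero of $w$, with $c=\infty$ for the moment if there is none. By (5),
$$c\le\sqrt{2/p}<1\quad(p>2),\qquad c\ge\sqrt{2/p}>1\quad(p<2).\tag{9}$$
Define
$$h(x)=pw(x)-xw'(x),\qquad F(x,D)=\lambda^pw(s)-w(x)+Dw'(x).$$
Then $h(x)>0$ for $0\le x\le c$. Equation (E) says that $\sigma F(x,\cdot)\le0$ on $I(x)$, with equality exactly at the optimal $D$. Differentiation gives
$$\partial_DF=\lambda^{p-1}w'(s)+D\lambda^{p-2}h(s)+w'(x).\tag{10}$$

**Lemma 4.** The number $c$ is finite and $w'$ is Lipschitz on $[0,c]$. For $0<x\le c$, every optimal $D$ satisfies $0<s<x$. For almost every $x\in(0,c)$ and every $D$ optimal at $x$,
$$w''(x)+h(x)=Dh'(x),\qquad \sigma h'(x)<0.\tag{11}$$

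*Proof.* **Step 1: $s=x$ is never optimal.** Suppose it is. Then $x<1$, $D=(1+\lambda)x$ and $xD=\lambda-1$. The equation $F=0$ gives $-xw'(x)=aw(x)$, where $a=(\lambda^p-1)/(\lambda+1)$. In particular $w(x)>0$. With $L=\log\lambda$, (10) becomes
$$
\begin{aligned}
x\,\partial_DF&=w(x)\big[p(\lambda-1)\lambda^{p-2}-a(1+\lambda^{p-2})\big]\\
&=\frac{2\lambda^{p-1}w(x)}{\lambda+1}\big[(p-1)\sinh L-\sinh((p-1)L)\big].
\end{aligned}
$$
Strict convexity of $\sinh$ on $[0,\infty)$ gives $\sigma\partial_DF<0$. So $\sigma F>0$ just to the left of the right endpoint of $I(x)$, a contradiction.

**Step 2: identities at an interior optimum.** Parametrise the truncated interval $I(x)\cap(0,R]$ affinely by $[0,1]$. This exhibits $-w'$, on compact subsets of $J\setminus\{0\}$, as an extremum of uniformly Lipschitz functions. So $w'$ is locally Lipschitz there.

Suppose $w''(x)$ exists and $D$ is optimal with $0<s<x$. Then $\sigma F$ has a local maximum in both variables at $(x,D)$. The equations $F=0$ and $\partial_xF=0$ read
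$$\lambda^pw(s)=w-Dw',\qquad\lambda^{p-1}w'(s)=Dw''-w',$$
where functions without an argument are evaluated at $x$. Together with $\partial_DF=0$ they give
$$w''=-\lambda^{p-2}h(s).\tag{12}$$
Substitute these three identities into $\lambda^ph(s)=p\lambda^pw(s)-(D-x)\lambda^{p-1}w'(s)$. The result is $w''+h=D\big((p-1)w'-xw''\big)$, that is,
$$Dh'=w''+h=h(x)-\lambda^{p-2}h(s).\tag{13}$$

**Step 3: a continuity argument.** Call a real number $x$ with $0<x\le c$ *good* if every $D$ optimal at $x$ satisfies
$$D>x\qquad\text{and}\qquad\sigma\big(\lambda^{p-2}h(s)-h(x)\big)>0.$$
By (6), $\lambda^{p-2}h(s)-h(x)=2p(p-2)x^2+O(x^3)$, so all small $x$ are good. Optimal values of $D$ are locally bounded, and limits of optimal pairs are optimal. Hence, if some point is not good, there is a smallest such point $b$.

By Steps 1 and 2, (11) holds almost everywhere on $(0,b)$. In particular $\sigma h$ decreases on $[0,b]$. Thus, for every $D\in I(b)$,
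$$\sigma\lambda^{p-2}h(s)>\sigma h(s)\ge\sigma h(b).$$
Next put $\eta(x)=(w-xw')(1+x^2)^{-p/2}$. Almost everywhere on $(0,b)$,
$$\eta'=-x(1+x^2)^{-p/2-1}(w''+h-xh')=-x(1+x^2)^{-p/2-1}(D-x)h'.$$
So $\sigma\eta$ is strictly increasing, and $\eta(b)\ne\eta(0)=1$. Therefore
$$F(b,b)=(1+b^2)^{p/2}(1-\eta(b))\ne0,$$
and $D=b$ is not optimal at $b$. This makes $b$ good, a contradiction. So all points are good, which proves $s>0$ and (11).

**Step 4.** If $c=\infty$, then $p<2$ and $h\ge h(0)=p$. Hence $(x^{-p}(1-w))'=x^{-p-1}(h-p)\ge0$. This forces $w\to-\infty$, a contradiction. Finally, $w''$ is bounded on $(0,c)$ by (12). ∎

## 4. Proof of the inequalities

Put $\gamma=h(c)/p>0$. From now on, **redefine**
$$w(x)=\gamma\big(1-(x/c)^p\big)\qquad(x>c),$$
and extend $w$ evenly to $\mathbb R$. Since $w'(c)=-p\gamma/c$, the new function is $C^1$ with locally Lipschitz derivative.

The function $h=pw-xw'$ is even and equals $p\gamma$ for $|x|\ge c$. So $\sigma h$ is nonincreasing on $[0,\infty)$. For $|x|>c$,
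$$w''+h=p\gamma\big[1-(p-1)\,c^{-2}\,(|x|/c)^{p-2}\big].$$
By (9), the three factors in the last product are all at least $1$ if $p>2$, and all at most $1$ if $p<2$. Together with (11), this gives
$$\sigma(w''+h)\le0\quad\text{a.e. on }\mathbb R.\tag{14}$$

Define $W(x,t)=t^{p/2}w(x/\sqrt t)$ for $x\in\mathbb R$, $t>0$. Then
$$\sigma W(x,t)\ge\sigma\gamma\big(t^{p/2}-c^{-p}|x|^p\big).\tag{15}$$
Indeed, $\sigma x^{-p}\big[w(x)-\gamma(1-(x/c)^p)\big]$ vanishes for $x\ge c$, and on $(0,c)$ its derivative is $-\sigma x^{-p-1}(h-p\gamma)\le0$.

**Proposition 5.** For all $x,d\in\mathbb R$ and $t>0$,
$$\sigma W(x+d,t+d^2)\le\sigma\big[W(x,t)+W_x(x,t)\,d\big].$$

*Proof.* By evenness we may assume $d\le0$. We fix the landing point $(z,T)=(x+d,t+d^2)$ and vary the starting point. For $0\le u<\sqrt T$ let
$$\Delta(u)=W(z+u,T-u^2)-uW_x(z+u,T-u^2)-W(z,T).$$
We have $\Delta(0)=0$ and must show $\sigma\Delta\ge0$. Put
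$$y=\sqrt{T-u^2},\qquad r=(z+u)/y,\qquad v=u/y.$$
The function $\Delta$ is locally Lipschitz. The derivative $dr/du=(T+zu)/y^3$ vanishes at most once, so null sets of values of $r$ correspond to null sets of values of $u$. The chain rule gives, almost everywhere,
$$\Delta'(u)=-u\,[W_{xx}+2W_t-2uW_{xt}]=-uy^{p-2}\big[w''(r)+h(r)-vh'(r)\big].$$
For $0<|r|<c$ let $D$ be optimal at $|r|$. By (11) and (14), the following hold almost everywhere.

1. If $|r|>c$, then $h'(r)=0$, so $\sigma\Delta'\ge0$.
2. If $-c<r<0$, the last bracket equals $(D+v)h'(|r|)$, so $\sigma\Delta'\ge0$.
3. If $0<r<c$, it equals $(D-v)h'(r)$, so $\sigma\Delta'$ has the sign of $D-v$.

If $z\ge0$, then $v\le r<D$ in case 3. So $\sigma\Delta$ is nondecreasing and we are done.

Let $z<0$ and put $\rho=|z|/\sqrt T$. For $u\le|z|$ we have $r\le0$, and hence $\sigma\Delta\ge0$. This finishes the proof if $\rho\ge1$.

Suppose $\rho<1$. As $u$ runs from $|z|$ to $\sqrt T$, $r$ increases from $0$ to $\infty$, and $s(r,v)=\rho$ throughout. By case 1 it suffices to treat $0<r\le c$.

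*Suppose $\rho>c$.* Then $p>2$ by (9). Also $W(z,T)<0$, $w(r)\ge0$ and $w'(r)\le0$. So $\Delta>0$, as required.

*Suppose $\rho\le c$.* For $\rho\le r\le c$ we have $v\in I(r)$, and (E) gives $\sigma\Delta=-\sigma y^pF(r,v)\ge0$. For $0<r<\rho$ we have $s(r,v)=\rho>r>s(r,D)$, so $v>D$. By case 3, $\sigma\Delta$ is nonincreasing on this range. It is therefore at least its value at $r=\rho$, which is nonnegative. ∎

**Vector increments.** By (14) and the monotonicity of $\sigma h$, for $r>0$,
$$\sigma w'(r)\le-\int_0^r\sigma h\le-\sigma rh(r).$$
For $z\in\mathbb R$, $T>0$ and $\theta>0$, with $r=\sqrt{(z^2+\theta)/(T+\theta)}$, it follows that
$$\frac{d}{d\theta}\,\sigma W\big(\sqrt{z^2+\theta},\,T+\theta\big)=\frac\sigma2(T+\theta)^{p/2-1}\Big(\frac{w'(r)}r+h(r)\Big)\le0 .$$
Let $x,d$ be vectors. Choose a unit vector $e$ with $x=|x|e$, and write $d=ae+d^\perp$ with $d^\perp\perp e$. The monotonicity in $\theta$ on $[0,|d^\perp|^2]$, followed by Proposition 5, yields
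$$
\begin{aligned}
\sigma W(|x+d|,t+|d|^2)&\le\sigma W(|x|+a,t+a^2)\\
&\le\sigma\big[W(|x|,t)+W_x(|x|,t)\langle e,d\rangle\big].
\end{aligned}\tag{16}
$$
The linear term vanishes if $x=0$.

**Proof of (2) and (3).** We may assume that the right side is finite, so that every $d_n\in L^p$. Let $\varepsilon>0$ and $S_n^2=\sum_{k\le n}|d_k|^2$. We have $|W|\le C(|x|+\sqrt t)^p$ and $|W_x|\le C(|x|+\sqrt t)^{p-1}$. So all terms of (16) are integrable at $(x,t,d)=(f_{n-1},\varepsilon+S_{n-1}^2,d_n)$, and the linear term has mean zero.

Iterate, and at the last step use (16) at $(0,\varepsilon,f_0)$. With (15) we obtain
$$\sigma\gamma\,\mathbb E\big[(\varepsilon+S_n^2)^{p/2}-c^{-p}|f_n|^p\big]\le\sigma\,\mathbb EW(|f_n|,\varepsilon+S_n^2)\le\sigma\varepsilon^{p/2}.$$
Let $\varepsilon\to0$ and then $n\to\infty$. ∎

## 5. Sharpness

For $x\in(0,c]$ let $D(x)$ be the smallest optimal value, and let $s(x)=s(x,D(x))$. The function $D$ is bounded and lower semicontinuous. There is a constant $A>0$ with
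$$1/s(x)\le1/x+A\qquad(0<x\le c).\tag{17}$$
Near $0$ this follows from (6). Away from $0$ it follows from $s>0$ and compactness of the set of optimal pairs.

**One jump.** Fix $0<r<b\le c$ and put $\overline G(x)=\exp(-\int_r^x du/D(u))$. Let $\Gamma\in(r,b]$ satisfy $\mathbb P(\Gamma>x)=\overline G(x)$ for $r\le x<b$. Since $D(u)\ge u$,
$$\mathbb P(\Gamma=b)=\overline G(b)\ge r/b.\tag{18}$$
For $\varphi\in C^1[r,b]$ and $r\le x\le b$ define
$$N^\varphi_x=\varphi(x)\mathbf 1_{\{x<\Gamma\}}+\big(\varphi(\Gamma)-D(\Gamma)\varphi'(\Gamma)\mathbf 1_{\{\Gamma<b\}}\big)\mathbf 1_{\{x\ge\Gamma\}}.$$
This is a bounded single jump martingale [7, Lemma 3.1 and Theorem 3.5(c)]. Directly, its martingale property is the integrated form of $(\varphi\overline G)'=-(\varphi-D\varphi')\,\overline G/D$.

Write $N$ for the martingale with $\varphi(x)=x$, and $\delta=D(\Gamma)\mathbf 1_{\{\Gamma<b\}}$ for the size of its jump. Since $F(x,D(x))=0$, we have $W(N_b,1+\delta^2)=N_b^w$. Hence
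$$\mathbb EW(N_b,1+\delta^2)=w(r).\tag{19}$$

**Concatenation.** Fix $0<r_0<b\le c$ and start with $M_0=r_0$, $Y_0=1$. Given the process up to the integer time $n$, let $r_n=|M_n|/Y_n\in(0,b]$.

* If $r_n=b$, both $M$ and $Y$ stay constant from then on.
* Otherwise, run $\operatorname{sgn}(M_n)Y_nN$ during $[n,n+1]$, with $r=r_n$, fresh randomness and a linearly rescaled clock. Put $Y_{n+1}=Y_n\sqrt{1+\delta^2}$.

In the second case, $r_{n+1}=b$ if $\Gamma=b$, and $r_{n+1}=s(\Gamma)\in(0,b)$ otherwise. The process $M$ is a real martingale. Writing $[M]_n=M_0^2+\sum_{0<t\le n}(\Delta M_t)^2$, we have
$$[M]_n=Y_n^2-1+r_0^2,\qquad\sup_{t\le n}|M_t|\le bY_n,\qquad\mathbb E\big[Y_n^p\,w(r_n)\big]=w(r_0).\tag{20}$$
The last identity follows from (19) and homogeneity.

By (17) and $\Gamma\ge r_n$, we have $r_n\ge(r_0^{-1}+An)^{-1}$. By (18),
$$\mathbb P(r_n<b)\le\prod_{k=0}^{n-1}\Big(1-\frac1{b(r_0^{-1}+Ak)}\Big)\longrightarrow0 .$$
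So almost surely $r_n=b$ for all large $n$. Let $Y_\infty=\lim_n Y_n$.

On $[0,n]$, the total variation of $M$ is bounded by a deterministic constant. Sample $M$ along partitions of $[0,n]$ with mesh tending to zero. The square functions of the resulting discrete martingales converge boundedly to $[M]_n^{1/2}$. Their terminal value is $M_n$, and their maximal functions are at most $bY_n$. It therefore suffices to test the inequalities on $M$ restricted to $[0,n]$.

**The case $p<2$.** Take $r_0=1$ and any $b\in(1,c)$, which is possible by (9). Then $[M]_n=Y_n^2$, and (20) gives $\mathbb EY_n^p\le w(1)/w(b)$. So $Y_\infty\in L^p$. By dominated convergence,
$$\|M_n\|_p\big/\big\|[M]_n^{1/2}\big\|_p\longrightarrow b .$$
Letting $b\uparrow c$ shows that (2) is sharp.

**The case $p>2$.** Take $r_0=c/2$ and $b=c$. If $Y_\infty\in L^p$, dominated convergence in (20) would give $w(r_0)=w(c)\,\mathbb EY_\infty^p=0$, which is false. So $\|Y_n\|_p\to\infty$. Since $[M]_n^{1/2}\ge Y_n-1$,
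$$\frac{\|[M]_n^{1/2}\|_p}{\|\sup_{t\le n}|M_t|\,\|_p}\ge\frac{\|Y_n\|_p-1}{c\,\|Y_n\|_p}\longrightarrow\frac1c .$$
Thus (3) is sharp, even with $\|f^*\|_p$ on the right. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

**(a)** For $p=4$ we have $w_0=1-2x^2-x^4$, and (8) is an exact polynomial identity with right side $-2D^2(D-2x)^2$. So $w_0$ solves (E), and $c_4^2=\sqrt2-1$. The optimal jump is the reflection $x\mapsto-x$.

**(b)** The lower bounds are (9). For the upper bounds put $j=-w'/h$ on $[0,c]$. Then $j(0)=0$ and $1-xj=pw/h$, so $xj\le1$ and $cj(c)=1$. From (11) and $h'=(p-1)w'-xw''$ we obtain, almost everywhere,
$$\frac{h'}h=\frac{x-(p-1)j}{1+xD},\qquad j'=1+\big((p-1)j-x\big)\frac{D+j}{1+xD}.\tag{21}$$
By (11), $(p-1)j-x$ has sign $\sigma$. The last fraction in (21) is nondecreasing in $D$, because $xj\le1$. For $x<1$ we have $D\le2x/(1-x^2)$, and therefore
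$$\sigma j'\le\sigma\Psi(x,j),\qquad\Psi(x,j):=1+\big((p-1)j-x\big)\frac{2x+(1-x^2)j}{1+x^2}.$$
The function $g(x)=x/(1-(p-2)x^2)$ satisfies $g(0)=0$ and
$$g'-\Psi(x,g)=\frac{(p-1)(p-2)x^4}{(1-(p-2)x^2)^2},$$
which has sign $\sigma$. By the comparison theorem for ordinary differential equations, $\sigma j\le\sigma g$ on $[0,\min(c,1)]$, as long as the denominator of $g$ is positive.

If $p>2$ and $c^2<1/(p-1)$, this gives $1=cj(c)\le cg(c)<1$, a contradiction.

If $p<2$, it gives $j(1)\ge1/(3-p)$. The last fraction in (21) is at most $1/x$, so $j'\ge(p-1)j/x$ on $[1,c]$. Hence $1=cj(c)\ge c^p/(3-p)$.

**(c)** With $m$ as in (1), let $Z=e^{-x^2/2}(w'm-wm')$ and $a=\min(c,\nu_p)$. Then $Z(0)=0$ and $Z'=e^{-x^2/2}m\,(w''+h)$. By (11), $\sigma Z(a)<0$. But $Z(a)\ge0$ if $a=\nu_p$, and $Z(a)\le0$ if $a=c$. So $a\ne\nu_p$ for $p>2$, and $a\ne c$ for $p<2$.

**(d)** Steps 1 and 3 of Lemma 3 apply to (4). They give a unique solution $v$ on $[0,\infty)$, with $v'(x)\le-x$. It has a unique zero $\xi\le\sqrt2$.

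For $p\ge8$ let $v_p(x)=w(x/\sqrt p)$ on $[0,2]$, where $w$ is the unmodified solution of (E). Then $v_p$ solves (4) with $e^{D^2/2}$, the argument $D-x$ and the endpoint $2x$ replaced respectively by
$$(1+D^2/p)^{p/2},\qquad\frac{D-x}{\sqrt{1+D^2/p}},\qquad\frac{2x}{1-x^2/p}.$$
Here $D\le4x\le8$ and $(1+D^2/p)^{p/2}\le e^{D^2/2}$. So the contraction estimate (7) holds for these equations with $K$ independent of $p$.

Each of the three replacements changes the corresponding quantity by $O(x^3/p)$. Hence $v$ satisfies the equation for $v_p$ with error $O(x/p)$, uniformly on $[0,2]$. The contraction estimate gives $v_p\to v$ uniformly on $[0,2]$. All these functions are strictly decreasing, so their zeros converge: $\sqrt p\,c_p\to\xi$. ∎

## References

1. K. Bogdan and M. Więcek, *Burkholder inequality by Bregman divergence*, arXiv:2103.06358.
2. D. L. Burkholder, *Martingale transforms*, Ann. Math. Statist. 37 (1966), 1494–1504.
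3. D. L. Burkholder, *Sharp inequalities for martingales and stochastic integrals*, Astérisque 157–158 (1988), 75–94.
4. D. L. Burkholder, *The best constant in the Davis inequality for the expectation of the martingale square function*, Trans. Amer. Math. Soc. 354 (2002), 91–105.
5. B. Davis, *On the $L^p$ norms of stochastic integrals and other martingales*, Duke Math. J. 43 (1976), 697–704.
6. A. M. Garsia, *Martingale Inequalities: Seminar Notes on Recent Progress*, Benjamin, 1973.
7. M. Herdegen and S. Herrmann, *Single jump processes and strict local martingales*, Stochastic Process. Appl. 126 (2016), 337–359.
8. A. Osękowski, *Two inequalities for the first moments of a martingale, its square function and its maximal function*, Bull. Polish Acad. Sci. Math. 53 (2005), 441–449.
9. A. Osękowski, *Sharp Martingale and Semimartingale Inequalities*, Monografie Matematyczne 72, Birkhäuser, 2012.
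10. Y. Pang, *A short proof of an identity related to Type IV superorthogonality*, arXiv:2312.15533.
11. A. O. Pittenger, *Note on a square function inequality*, Ann. Probab. 7 (1979), 907–908.
12. G. Wang, *Sharp square-function inequalities for conditionally symmetric martingales*, Trans. Amer. Math. Soc. 328 (1991), 393–419.
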